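\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\def\cA{\mathscr{A}}\def\cB{\mathscr{B}}\def\cC{\mathscr{C}}
\def\cD{\mathscr{D}}\def\cH{\mathscr{H}}\def\cO{\mathscr{O}}
\def\cS{\mathscr{S}}\def\cT{\mathscr{T}}\def\cU{\mathscr{U}}
\def\BZ{\mathbb{Z}}\def\sD{\mathsf{D}}\def\Db{\mathsf{D}^{\rm b}}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}\def\ext{\operatorname{ext}}
\def\Ker{\operatorname{Ker}}\def\Coker{\operatorname{Coker}}
\def\coh{\operatorname{coh}}\def\rk{\operatorname{rk}}
\def\thick{\operatorname{thick}}\def\add{\operatorname{add}}
\def\pth{\rightsquigarrow}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Notation}[Lemma]{Notation}

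\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[Hereditary categories with Serre duality]
{The classification of hereditary categories with Serre duality, and
cluster categories of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper classifies the $\Ext$-finite hereditary abelian categories
with Serre duality over an algebraically closed field, up to derived
equivalence. No chain condition is imposed, and the Grothendieck group
may have any rank.

Each such category $\cH$ has a cluster category, the $2$-Calabi-Yau
orbit category $\Db(\cH)/\tau^{-1}[1]$; see \cite{Keller}. Holm and
J\o rgensen \cite{HJ} studied one of infinite rank, with
Auslander-Reiten (AR) quiver $\BZ A_\infty$. They linked it to the
classification programme for hereditary categories, and asked whether
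the other infinite Dynkin quivers give similar categories. Behind this
lies the problem of finding all the examples of infinite rank.

That problem has been solved under various extra hypotheses. Reiten and
Van den Bergh \cite{RVdB} treated noetherian categories, and Happel
\cite{Happel} categories with a tilting object. Ringel \cite{Ringel}
showed that there are more examples. Van Roosmalen classified those
which are directed \cite{vR08}, uniserial \cite{vR12}, numerically
finite \cite{vR16}, or without exceptional objects \cite{vR16}. Berg and
van Roosmalen \cite{BvR11}, \cite{BvR14} dealt with categories generated
by preprojectives. Our first main result removes all these hypotheses.

{\bf Theorem A. }
{\em
Let $\cH$ be a connected $\Ext$-finite hereditary abelian category with
Serre duality over an algebraically closed field. Then $\cH$ is derived
equivalent to one of the following.
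\begin{enumerate}
\item The finitely presented representations of a strongly locally
finite thread quiver.
\item A tube or a big tube.
\item The coherent sheaves on a threaded curve.
\end{enumerate}
Conversely, all of these are $\Ext$-finite and hereditary with Serre
duality.
}

Thread quivers \cite{BvR14} are quivers in which some arrows are
replaced by infinite linear orders. Big tubes \cite{vR12} are tubes with
infinitely many simple objects. A threaded curve is a weighted smooth
projective curve whose weights may be infinite linear orders; see
Definition \ref{def:curve}. Examples on the projective line were pointed
out in \cite{vR12}.

The proof rests on our second main result, which says that infinite rank
is only ever reached as a limit.

{\bf Theorem B. }
{\em
Every object of $\Db(\cH)$ lies in an admissible subcategory which is
numerically finite.
}

So $\Db(\cH)$ is a directed union of categories from the list in
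\cite{vR16}. It is not clear at this point that a union of wild quiver
categories is again given by a quiver, since each object might become
regular sooner or later. We exclude this by estimates which hold
uniformly for all wild quivers.

Our third main result answers Question (4) of \cite{HJ} for cluster
categories of hereditary categories. Those of other infinite Dynkin
types, see \cite{LP}, necessarily have additional components.

{\bf Theorem C. }
{\em
Suppose that the AR quiver of $\Db(\cH)/\tau^{-1}[1]$ is $\BZ\Delta$ for
a connected infinite quiver $\Delta$. Then $\Delta$ has type $A_\infty$,
and $\Db(\cH)/\tau^{-1}[1]$ is the category of Holm and J\o rgensen.
}

Several tools come from earlier work. The use of the cone of a morphism
$X\to\tau X$ to lower $\dim\Ext^1(X,X)$, and of twist functors to recover
a curve, goes back to \cite{vR16}. Lemma \ref{lem:nonbrick} is in the
spirit of \cite[lem.\ 4.1]{HR}. The light cone distance of Section
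\ref{sec:union}, and the idea of choosing a section with small light
cones, are due to Berg and van Roosmalen \cite{BvR10}, \cite{BvR11}.

The plan is as follows. Section \ref{sec:basic} collects standard facts.
Section \ref{sec:red} has four reduction lemmas, Section \ref{sec:tube}
deals with homogeneous tubes, and Section \ref{sec:B} proves Theorem B.
Section \ref{sec:wild} establishes the uniform estimates, which Section
\ref{sec:union} applies to unions of quiver categories. Section
\ref{sec:A} proves Theorems A and C, and Section \ref{sec:Q} lists some
questions.

\begin{Notation}
We write $\Hom^i(X,Y)=\Hom(X,Y[i])$. The dimensions of $\Hom$ and
$\Ext^1$ are $\hom$ and $\ext$, the Euler form is $\chi$, and
\[
  e(X)=\ext(X,X).
\]
An object is {\em rigid} if $e(X)=0$ and a {\em brick} if $\End X=k$.
Perpendicular categories refer to all the $\Hom^i$. A {\em path}
$X\pth Y$ is a chain of non-zero morphisms between indecomposable
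objects, and $Y$ is then a {\em successor} of $X$.
\end{Notation}

\section{Basic properties}
\label{sec:basic}

This section fixes the setting and states the results we quote.

\begin{Setup}
The field $k$ is algebraically closed. The category $\cH$ is essentially
small, $k$-linear, $\Ext$-finite, hereditary and abelian, and
$\sD=\Db(\cH)$ has a Serre functor $\nu=\tau[1]$.
\end{Setup}

\begin{Remark}[Subcategories]
The functor $\Ext^1$ is right exact in both variables, and the cone of a
morphism $f$ in $\cH$ is $\Coker f\oplus(\Ker f)[1]$. A thick subcategory
$\cB\subseteq\sD$ is $\Db(\cB\cap\cH)$, where $\cB\cap\cH$ is closed
under kernels, cokernels and extensions \cite{Bruning}. If $\cB$ is
admissible, then so are $\cB^\perp$ and ${}^\perp\cB$, and all three have
Serre functors, given by $\nu$ followed by the right adjoint of the
inclusion \cite{BK}. So they belong to our Setup.

A category is {\em numerically finite} if its Grothendieck group modulo
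the radical of $\chi$ has finite rank. This rank is additive on
semiorthogonal decompositions, since Serre duality identifies the left
and right radicals.
\end{Remark}

\begin{Definition}
A thick subcategory of $\sD$ is {\em finite} if it is admissible,
numerically finite, and generated by one object. A {\em hull} of $X$ is a
finite subcategory containing $X$.
\end{Definition}

If $\cB$ is finite, and $\cB'$ is finite in $\cB^\perp$ or in
${}^\perp\cB$, then $\cB$ and $\cB'$ generate a finite subcategory. A
rigid object of $\cH$ has a hull, because its summands can be ordered
into an exceptional sequence.

\begin{Remark}[Change of heart]
\label{rmk:heart}
Let $\sD$ be connected and different from $\Db(k)$. For indecomposable
$X$ and $Y$ there are paths $X\pth X[1]$ and $X\pth Y[n]$ for $n\gg0$.
So a non-empty proper class $\cU$ of indecomposables, closed under
successors, is the aisle of a bounded split t-structure. Its heart
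$\cH'=\add(\cU\setminus\cU[1])$ is hereditary and $\Db(\cH')\simeq\sD$;
see \cite{CR} and \cite[secs.\ 2 and 4]{vR16}.
\end{Remark}

\begin{Remark}[Known classifications]
\label{rmk:known}
Let $\cH$ be connected.
\begin{enumerate}
\item If $\cH$ is numerically finite, then it is derived equivalent to a
tube, to the representations of a finite acyclic quiver, or to the
coherent sheaves on a weighted smooth projective curve \cite{vR16}.
\item The categories $\cH$ with enough projectives are precisely those in
Theorem A(1); see \cite[thm.\ 1]{BvR14}.
\item If the subobjects of each indecomposable are linearly ordered, then
$\cH$ is directed, or it is a tube or a big tube \cite{vR12}.
\end{enumerate}
\end{Remark}

\section{Reduction lemmas}
\label{sec:red}

This section shows how to pass from an object to a simpler one.

\begin{Lemma}
\label{lem:serre}
If $Y\in\cH$ has a hull, then so does each object in the Serre
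subcategory generated by $Y$.
\end{Lemma}

\begin{proof}
Let $\cB$ be a hull of $Y$, let $U\subseteq Y$, and let $U'$ be the image
of $U$ under the left adjoint of $\cB^\perp\to\sD$. For
$R\in\cB^\perp\cap\cH$, the space $\Ext^1(U,R)$ is a quotient of
$\Ext^1(Y,R)=0$. So $\Hom^*(U',R)=\Hom^*(U,R)$ sits in degree $0$, and
$U'$ is a projective object of $\cB^\perp\cap\cH$. In particular it is
rigid, whence $Y\oplus U$ has a hull. Applying this to powers of $Y$
shows that any finitely many subquotients of $Y$ have a common hull. That
hull contains their extensions.
\end{proof}

\begin{Lemma}
\label{lem:red}
Let $X,Y\in\cH$ with $\Ext^1(X,Y)=0$, and let $Y$ have a hull. There are
a hull $\cB$ of $Y$ and an exact sequence $0\to K\to X\to J\to0$ with the
following properties.
\begin{enumerate}
\item $K\in{}^\perp\cB$ and $\Hom(K,J)=0$, and each morphism $X\to Y$
factors through $J$.
\item If $K$ has a hull in ${}^\perp\cB$, then $X\oplus Y$ has a hull.
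\item $e(K)\leq e(X)$. If equality holds, then $\Ext^1(X,J)=0$ and the
maps $\Ext^1(X,X)\to\Ext^1(K,X)\leftarrow\Ext^1(K,K)$ are bijective.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $\cB$ of minimal rank, and let $L$ be the left adjoint of its
inclusion. For $R\in\cB\cap\cH$, the space $\Hom^*(LX,R)=\Hom^*(X,R)$
sits in degrees $0$ and $1$. Hence $LX=H\oplus P[1]$ with $H\in\cH$ and
$P$ projective in $\cB\cap\cH$. We have
$\Hom(P,Y)\subseteq\Ext^1(X,Y)=0$, so $\cB\cap P^\perp$ is a hull of $Y$.
Minimality gives $P=0$.

Let $K$ and $J$ be the kernel and image of $X\to H$. Then $K$ is a
summand of the cocone, which lies in ${}^\perp\cB$, and (1) follows. In
(2), the object $K\oplus H\oplus Y$ has a hull, and Lemma
\ref{lem:serre} applies.

The map $\Ext^1(X,K)\to\Ext^1(K,K)$ is surjective, and
$\Ext^1(K,K)\to\Ext^1(K,X)$ is injective since $\Hom(K,J)=0$. So the
image of $\Ext^1(X,K)$ in $\Ext^1(X,X)$ has dimension at least $e(K)$,
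that is, $e(K)+\ext(X,J)\leq e(X)$. If $e(K)=e(X)$ then $\Ext^1(X,J)$
vanishes, as does its quotient $\Ext^1(K,J)$. Now (3) follows by counting
dimensions.
\end{proof}

The proof of (3) only used that $\Hom(K,J)=0$.

\begin{Lemma}
\label{lem:nonbrick}
Let $X\in\cH$ be indecomposable and not a brick. There is a brick $W$,
both a subobject and a quotient of $X$, such that all compositions
$W\to X\to W$ vanish. It can be chosen together with a subobject or
quotient $X'$ of $X$ as follows. The object $W$ is a subquotient of $X'$,
the complementary quotient or subobject of $X$ is a subquotient of a
power of $W$, and either
\begin{enumerate}
\item $e(X')<e(X)$, or
\item $X'\subseteq X$ with $\Hom(X',X/X')=0$, $e(X')\leq e(X)$ and
$\hom(X',X')<\hom(X,X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cS$ be the class of non-zero proper subobjects of $X$ which are
isomorphic to quotients of $X$. It contains the images of non-zero
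nilpotent endomorphisms, and of non-zero morphisms $W\to X$ and $X\to W$
for $W\in\cS$. Say that $W\in\cS$ is {\em monic} if each non-zero
$W\to X$ is a monomorphism, and define {\em epic} dually. Such objects
are bricks. Each $W\in\cS$ has a monic quotient: take a quotient in $\cS$
which minimises $\hom(-,X)$. Dually, it has an epic subobject.

Let $W\in\cS$ be a brick. Compositions $W\to X\to W$ vanish since $W$ is
not a summand of $X$. So $W$ lies in the kernel of each morphism from $X$
to a power of $W$.

Suppose that $\chi(X,W)\leq0$, and let $K$ be the kernel of an
epimorphism $X\to W$. Applying $\Hom(X,-)$ gives
\[
  e(K)\leq\ext(X,K)\leq e(X)+\chi(X,W)-1,
\]
so $X'=K$ satisfies (1). The case $\chi(W,X)\leq0$ is dual.

Suppose that $W$ is rigid. Let $K$ and $J$ be the kernel and image of the
universal morphism $X\to W^h$. We have $\Ext^1(J,W)=0$, so
$\Hom(K,W)=0$ and $\Ext^1(K,W)\cong\Ext^1(X,W)$. Hence $\Hom(K,J)=0$ and
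$e(K)\leq e(X)-\ext(K,J)$. Since $W$ is a quotient of $J$, we get (1) if
$\Ext^1(X,W)\neq0$. The case $\Ext^1(W,X)\neq0$ is dual. If
$\Ext^1(W,X)=0$ then $\Ext^1(J,X)=0$. So $\End X\to\Hom(K,X)=\End K$ is
onto, with kernel $\Hom(J,X)\neq0$, and (2) holds.

It remains to exclude that all bricks $W\in\cS$ have $e(W)$, $\chi(X,W)$
and $\chi(W,X)$ positive. Choose a monic $W_0$ which maximises
$\hom(W_0,X)$; this number is at most $\hom(X,X)$. Let $W_1$ be an epic
subobject of $W_0$ and $W_2$ a monic quotient of $W_1$. Pick a non-zero
linear form $\ell$ on $\Ext^1(W_1,W_1)$, and consider the pairing
\[
  \Hom(W_0,X)\times\Ext^1(X,W_1)\to k,\qquad
  (u,\eta)\mapsto\ell(\eta\circ u|_{W_1}).
\]
Each $u\neq0$ is a monomorphism, so pairs non-trivially with some $\eta$.
Therefore $\hom(W_0,X)\leq\ext(X,W_1)<\hom(X,W_1)$. Dually,
$\hom(X,W_1)<\hom(W_2,X)$. This contradicts the choice of $W_0$.
\end{proof}

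\begin{Lemma}
\label{lem:cone}
Let $X\in\cH$ be a non-rigid brick and $f:X\to\tau X$ a non-zero morphism
with kernel $K$ and cokernel $C$.
\begin{enumerate}
\item A proper quotient $Y$ of $\tau X$ has $\Ext^1(X,Y)=0$ and
$e(Y)\leq\hom(X,Y)$.
\item $\Hom(X,K)=0$ and $e(K)\leq\ext(X,K)$.
\item $\hom(X,C)+\ext(X,K)=2e(X)-2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\tau X$ is a brick, $\Hom(Y,\tau X)=0$. Moreover $\Ext^1(Y,Y)$ is
a quotient of $\Ext^1(Y,\tau X)$. Serre duality turns this into (1), and
(2) is similar. By (1) and (2), the left hand side of (3) is
$\chi(X,\tau X)-\chi(X,X)$.
\end{proof}

\section{Homogeneous tubes}
\label{sec:tube}

This section proves the following special case of Theorem B.

\begin{Proposition}
\label{pro:tube}
A brick $S\in\cH$ with $\tau S\cong S$ has a hull.
\end{Proposition}

\begin{proof}
We may assume that $\sD$ is connected and different from $\thick(S)$. The
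category $\cT=\thick(S)\cap\cH$ is a homogeneous tube; let $S_n$ be its
indecomposable of length $n$. By \cite{ST} there is an autoequivalence
$\Theta$ of $\sD$ with $\Theta S\cong S$, with a natural transformation
$1\to\Theta$ and triangles $\Hom^*(S,Y)\otimes S\to Y\to\Theta Y$.

{\em Step 1: No path leaves $\cT$ and returns.} Otherwise there is a path
from $\cT$ to $\cT$ whose inner terms $Y_1,\ldots,Y_m$ are outside $\cT$.
Applying $\Theta^n$ shows that $\Theta^nY_i\in\cH$ for all $n\in\BZ$. So
the kernel of $Y_1\to\Theta^nY_1$ is in $\cT$ for $n\geq0$. Each morphism
$S_n\to Y_1$ factors through this kernel, and hence has its own kernel in
$\cT$.

The functor $\Hom(-,Y_1)$ is exact on the AR sequences of $\cT$, so a
non-zero morphism $S\to Y_1$ extends to compatible morphisms
$S_n\to Y_1$. These are monomorphisms by the above. Dually, there are
epimorphisms $Y_m\to S_n$. The compositions $Y_m\to Y_1$ have strictly
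increasing images, so are linearly independent. This is absurd.

{\em Step 2: A rank function.} Apply Remark \ref{rmk:heart} to the
successors of $S[-1]$ outside $\cT[-1]$. We can then assume that
$\Hom(S,Y)=0$ for all indecomposable $Y\in\cH\setminus\cT$. Now $S$ is
simple, and $\rk Y=\chi(Y,S)$ is additive, non-negative and not
identically zero on $\cH$. If $\Hom(S,Y)=0$, write $Y(n)=\Theta^nY$.
These objects form an increasing chain in $\cH$, in which $Y(n-1)$ is the
kernel of the universal epimorphism $Y(n)\to S^{\rk Y}$.

Choose $L\in\cH$ of minimal positive rank $r$ and, subject to this, with
$(e(L),\hom(L,L))$ lexicographically minimal. Then $L$ is indecomposable.
It is a brick, since otherwise Lemma \ref{lem:nonbrick} gives $W$ with
$2\rk W\leq r$, so $\rk W=0$, and $X'$ contradicts minimality.

A non-zero morphism $L\to L(n)$ has image of rank $r$. Indeed, an image
of rank zero has no non-zero morphisms to $S$, so lies in $L(-1)$, and
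$L$ is a brick. A non-zero $f:L\to\tau L$ also has image of rank $r$.
Otherwise its kernel and cokernel have rank $r$, and one of them has
smaller $e$ by Lemma \ref{lem:cone}. So $\Coker f$ has rank zero, and its
quotients in $\cT$ have bounded length. Hence $f$ does not land in all
the $(\tau L)(-n)$. By Serre duality,
\begin{equation}
\label{equ:vanish}
  \Ext^1(L,L(n))=0\quad\text{for } n\gg0.
\end{equation}

{\em Step 3: The curve.} In the Serre quotient $\cH/\cT$, all $L(n)$ are
identified with $L$. By naturality, $\Hom(L(a),L(b))$ becomes a subspace
$\Lambda_{b-a}$ of the endomorphism ring which only depends on $b-a$. The
union $\Lambda$ of the $\Lambda_n$ is a filtered algebra, and a domain by
Step 2. The functor $\Hom(-,S)$ embeds $\Lambda_n/\Lambda_{n-1}$ in the
space of $r\times r$ matrices, compatibly with composition. For $n\gg0$
this is bijective, because $\dim\Lambda_n=\chi(L,L)+nr^2$ by
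\eqref{equ:vanish}.

So $\Lambda$ is a finitely generated domain of Gelfand-Kirillov dimension
one. It is commutative by \cite{SW} and Tsen's theorem, which forces
$r=1$. Hence $C=\operatorname{Proj}\bigoplus_n\Lambda_n$ is an integral
projective curve with a smooth point $\infty$ such that
$\Lambda_n=H^0(C,\cO(n\infty))$.

The rule $\cO(n\infty)\mapsto L(n)$ defines an exact functor $F$ from the
homotopy category of bounded complexes of sums of the $\cO(n\infty)$ to
$\sD$. For such a complex $M$, equation \eqref{equ:vanish} gives
\[
  \Hom^*_C(\cO(-m\infty),M)\cong\Hom^*(L(-m),FM)\quad\text{for }m\gg0.
\]
These $\cO(-m\infty)$ generate the perfect complexes on $C$, and these
$L(-m)$ generate all the $L(n)$. So $F$ kills acyclic complexes, and
induces a fully faithful functor from the perfect complexes on $C$ to
$\sD$. Its image contains $S=L(1)/L$.

Since $\cH$ is hereditary, it follows that an indecomposable perfect
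complex has cohomology in at most two consecutive degrees. For $y\in C$,
truncating a locally free resolution gives a perfect complex with
cohomology $k(y)$ in degree $0$ and otherwise only in degree $-3$. It
splits, so $k(y)$ is perfect and $C$ is smooth. Thus $\Db(\coh C)$ is
saturated, hence admissible in $\sD$ by \cite{BK}, and it is a hull of
$S$.
\end{proof}

\section{Existence of hulls}
\label{sec:B}

This section proves Theorem B; see Theorem \ref{thm:hull}.

\begin{Setup}
Suppose that some object of some category $\cH$ has no hull. Let $d$ be
the least value of $e(X)$ on such objects, with $\cH$ allowed to vary.
Then $d>0$. Call $X\in\cH$ {\em critical} if it has no hull and $e(X)=d$.
\end{Setup}

\begin{Lemma}
\label{lem:critical}
If $X$ is critical, then $\End X$ acts on $\Ext^1(X,X)$ from the left by
scalars, and $\cH$ contains a critical brick.
\end{Lemma}

\begin{proof}
We use induction on $\hom(X,X)$, the case of a brick being trivial.

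Let $X=X_1\oplus X_2$ with both summands non-zero. A non-split extension
of one summand by the other has a smaller endomorphism ring than $X$ and
the same class, so smaller $e$. It would have a hull, and so would $X$ by
Lemma \ref{lem:serre}. Hence there are no such extensions. We may assume
$e(X_2)\leq e(X_1)$, so $e(X_2)<d$. If $X_1$ had a hull, then so would
$X$, by Lemma \ref{lem:red} applied to the pair $X_2$, $X_1$. So $X_1$ is
critical, $\Ext^1(X,X)=\Ext^1(X_1,X_1)$, and induction applies.

Let $X$ be indecomposable and not a brick. The object $X'$ of Lemma
\ref{lem:nonbrick} has no hull by Lemma \ref{lem:serre}, so we are in
case (2) and $X'$ is critical. Endomorphisms of $X$ preserve $X'$, and
$\Ext^1(X,X)\cong\Ext^1(X',X')$ as in Lemma \ref{lem:red}(3). Induction
applies again.
\end{proof}

\begin{Lemma}
\label{lem:key}
Let $X$ be a critical brick and $f:X\to\tau X$ a morphism. If
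$Y\subseteq\Coker f$ has a hull and $\Ext^1(X,Y)=0$, then $\Hom(X,Y)=0$.
\end{Lemma}

\begin{proof}
Take $0\to K\stackrel{i}{\to}X\to J\to0$ from Lemma \ref{lem:red}. Then
$K$ is critical in ${}^\perp\cB\cap\cH$, so equality holds in part (3).
In particular, the connecting map $\End K=\Hom(K,X)\to\Ext^1(J,X)$ is
onto.

Let $u:X\to Y$ be a morphism. It factors through $J$. Pull the sequence
$0\to fX\to\tau X\stackrel{\pi}{\to}\Coker f\to0$ back to $J$. The
resulting class lifts to $\Ext^1(J,X)$, so comes from some
$\psi\in\End K$. This means that there is $g:X\to\tau X$ with
$gi=fi\psi$ and $\pi g=u$.

By Lemma \ref{lem:critical}, $\psi$ acts on $\Ext^1(K,K)$ by a scalar
$c$. For $\eta\in\Ext^1(X,K)$, the class $i(\psi-c)\eta\in\Ext^1(X,X)$
restricts to zero on $K$, so it is zero. Hence $fi(\psi-c)$ pairs to zero
with every $\eta$, and vanishes by Serre duality. So $g-cf$ factors
through $J$. But $\Hom(J,\tau X)$ is dual to $\Ext^1(X,J)=0$. Thus $g=cf$
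and $u=0$.
\end{proof}

For a critical brick $X$, put $V=\Hom(X,\tau X)$ and let $M$ be the cone
of $V\otimes X\to\tau X$. Among all critical bricks in all categories,
fix one for which
\begin{equation}
\label{equ:measure}
  \big(\dim\Hom^1(M,M),\ \dim\Hom^0(M,M)\big)
\end{equation}
is lexicographically minimal.

\begin{Lemma}
\label{lem:remove}
Let $Z$ be the cone of a non-zero $f\in V$. No exceptional object
$R\in X^\perp$ lying in $\cH$ or $\cH[1]$ satisfies either of the
following.
\begin{enumerate}
\item $R$ is a summand of $Z$.
\item $\Hom^1(R,Z)=0=\Hom^1(Z,R)$, and a non-zero, non-invertible
$\varphi\in\End Z$ factors through $R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $R$ exists. The object $X$ is a critical brick in
${}^\perp R$, and the corresponding cone $M'$ is the projection of $M$ to
${}^\perp R$. So there is a long exact sequence
\[
  N^n\to\Hom^n(M,M)\to\Hom^n(M',M')\to N^{n+1}
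\]
where $N^*=\Hom^*(M,R)\otimes\Hom^*(R,M)$. Since $\Hom^*(X,R)$ and
$\Hom^*(R,\tau X)$ vanish, the morphism $Z\to M$ induced by $f$ gives
\begin{align*}
  \Hom^a(M,R)&=\Hom^a(Z,R)=\Hom^a(\tau X,R),\\
  \Hom^b(R,M)&=V\otimes\Hom^b(R,Z)=V\otimes\Hom^{b+1}(R,X).
\end{align*}
Hence $N^2=0$. Moreover $N^1$ is $\Hom^1(M,R)\otimes\Hom^0(R,M)$ if
$R\in\cH$, and $\Hom^0(M,R)\otimes\Hom^1(R,M)$ if $R\in\cH[1]$. We get a
contradiction to the minimality of \eqref{equ:measure} if $N^1$ has
non-zero image, or if $N^1=0$ and $N^0$ has non-zero image.

In case (1), $R$ is a summand of $M$, so one of these occurs. In case (2)
we have $N^1=0$. Write the triangle as
$X\to\tau X\stackrel{\pi}{\to}Z\stackrel{\delta}{\to}X[1]$. The
factorisation of $\varphi$ gives morphisms $M\to R\to M$ whose
composition with $\tau X\to M$ and $M\to V\otimes X[1]$ is
$f\otimes\delta\varphi\pi$. If this were zero, then $\varphi\pi=c\pi$ for
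a scalar $c$, since $\tau X$ is a brick. As $\Hom(X[1],Z)=0$ by Lemma
\ref{lem:cone}(2), we would get $\varphi=c$, which is false. So $N^0$ has
non-zero image.
\end{proof}

\begin{Theorem}
\label{thm:hull}
Every object of $\sD$ has a hull.
\end{Theorem}

\begin{proof}
Otherwise we have the critical brick $X$ fixed above. By Proposition
\ref{pro:tube}, no element of $V$ is invertible. Lemmas \ref{lem:cone}
and \ref{lem:key} have duals, obtained by applying them to $\tau X$ in
$\cH^{\rm op}$, and the conditions of Lemma \ref{lem:remove} are
self-dual.

Suppose that some non-zero $f\in V$ has kernel $K\neq0$ and cokernel
$C\neq0$. By Lemma \ref{lem:cone}, one of them has $e<d$, and so has a
hull. By Lemma \ref{lem:key} or its dual it lies in $X^\perp$, and it is
then rigid by Lemma \ref{lem:cone}. This contradicts Lemma
\ref{lem:remove}(1).

So each non-zero $f\in V$ is a monomorphism or an epimorphism. As $X$ is
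a brick, this implies $\Hom(\tau X,X)=0$. Note that $\tau f$ is a
monomorphism when $f$ is, because $\Coker f$ has no projective summand.
We claim that
\begin{equation}
\label{equ:hopf}
  \hom(X,\tau^2X)\geq2d-1.
\end{equation}
If the non-zero elements of $V$ are all of the same kind, then the
bilinear map $(h,g)\mapsto\tau h\circ g$ has no zero divisors, and Hopf's
lemma gives \eqref{equ:hopf}. Otherwise $V$ contains a monomorphism $m$
and an epimorphism $p$. The spaces $\tau m\circ V$ and $\tau V\circ p$
have dimension $d$. If $\tau m\circ g=\tau h\circ p$, then $g$ kills
$\Ker p$ and so is a multiple of $p$. This gives \eqref{equ:hopf} again.

By duality we may assume that some $f\in V$ is a monomorphism. Let
$C=\Coker f$, so $\hom(X,C)=2d-2$. We find an indecomposable $W$, both a
subobject and a quotient of $C$, which has a hull.

If $C$ is a brick, then $\chi(C,C)=3(1-d)+\hom(X,\tau^2X)\geq2-d$, so
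$e(C)<d$ and we take $W=C$. If $C$ is decomposable, take a summand with
$\hom(X,W)<d$, and use Lemma \ref{lem:cone}(1). In the remaining case,
take $W$ from Lemma \ref{lem:nonbrick}. Both $W$ and $C/W$ are proper
quotients of $\tau X$, so $\hom(X,W)+\hom(X,C/W)=2d-2$, and one of them
has a hull. Since $W$ is a quotient of $C/W$, it has a hull in either
event.

By Lemmas \ref{lem:key} and \ref{lem:cone}, the object $W$ lies in
$X^\perp$ and is exceptional. In the first two cases this contradicts
Lemma \ref{lem:remove}(1). In the third we check condition (2) of that
lemma. We have $\Hom^1(W,C)=\Hom^2(W,X)=0$. The space
$\Hom^1(C,W)=\Hom^1(\tau X,W)$ is dual to $\Hom(W,\tau^2X)$. A non-zero
element of the latter gives a non-zero $h\in V$ such that $\tau h$
factors through $W$, so $\tau h\circ h=0$. This is impossible whether $h$
is a monomorphism or an epimorphism. Finally, $C\to W\to C$ is non-zero
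and not invertible.
\end{proof}

\section{Uniform estimates for wild quivers}
\label{sec:wild}

This section shows that a bounded number of translates of a non-rigid
module generate a transjective object, and locates that object. All
constants are independent of the quiver. See \cite{Kerner} for background.

\begin{Setup}
Let $Q$ be a connected wild acyclic quiver with at least nine vertices,
and $\cC$ the AR component of $\Db(kQ)$ containing the projectives. Each
vertex of $\cC$ lies {\em over} a vertex of $Q$, namely its $\tau$-orbit.
We think of $\tau^{-1}p$ as later than $p$.

Each slice $\Sigma\subset\cC$ consists of the indecomposable projectives
in a heart which is the module category of a reorientation of $Q$. These
hearts have the same regular modules. We use the following standard facts.
\begin{itemize}
\item A finite subset of $\cC$ lies on a slice if and only if there is no
path $p\pth\tau q$ with $p$ and $q$ in the subset.
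\item If $F\subset\cC$ is non-empty, proper and closed under successors,
then $\{p\in F\mid\tau p\notin F\}$ is a slice.
\item If there is a path $p\pth q$ but none $p\pth\tau q$, then
$\Hom(p,q)\neq0$.
\item For $X\neq0$, we have $\Hom^*(p,X)\neq0$ for all but finitely many
$p\in\cC$.
\end{itemize}
\end{Setup}

\begin{Definition}
A {\em cell} is a subquiver $E$ of a slice, not necessarily full, which
is Euclidean with at most nine vertices. The {\em core} of $Q$ is the set
of vertices lying under a cell. The connected components of its
complement are the {\em threads}.
\end{Definition}

\begin{Lemma}
\label{lem:threads}
A thread is a path attached to the core at one or both ends, or a graph
of type $D_n$, $n\geq3$, attached at the end of its long arm. In
particular, the support of a non-rigid indecomposable module meets the
core.
\end{Lemma}

\begin{proof}
Let $v$ be a vertex outside the core, of valence at least three. It is on
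no double edge, no short cycle and no $\widetilde D_4$, so it has exactly
three neighbours. If two of them were not leaves, then $v$ would be the
centre of a subtree of type $E_6$. Enlarge this tree one vertex at a
time. By nine vertices it has ceased to be Dynkin, and the first
Euclidean subtree to appear contains $v$, a contradiction. So two
neighbours of $v$ are leaves. The lemma follows since $Q$ is connected
and wild. (For $n=3$, the end of the long arm is the middle vertex.)
\end{proof}

Realise the arrows of $\cC$ by irreducible morphisms, compatibly with
$\tau$. For $X\in\Db(kQ)$ and a cell $E$, the spaces $\Hom(p,X)$ with
$p\in E$ form an $E$-module $X|_E$, and $X|_{\tau^{-1}E}=(\tau X)|_E$.
After choosing a slice through $E$, we view $E$-modules as modules over
that slice, extended by zero. Their own AR translation is $\tau_E$.

\begin{Lemma}
\label{lem:restrict}
For a module $X$ and $n\geq1$, there are a monomorphism
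$\tau_E^n(X|_E)\to\tau^nX$ and an epimorphism
$\tau^{-n}X\to\tau_E^{-n}(X|_E)$.
\end{Lemma}

\begin{proof}
For an $E$-module $N$, the restriction
$\Ext^1(X,N)\to\Ext^1_E(X|_E,N)$ is onto, by the standard description of
$\Ext^1$ as a cokernel indexed by arrows. Dualising gives an injection
$\Hom(N,\tau_E(X|_E))\to\Hom(N,\tau X)$, natural in $N$. By Yoneda's
lemma it is induced by a monomorphism. Now iterate, using that $\tau_E$
is left exact. The second claim is dual.
\end{proof}

\begin{Definition}
The object $X$ {\em rises} on $E$ if $X|_E$ is not preprojective, and
{\em falls} on $E$ if $X|_E$ is not preinjective. It is {\em $m$-active}
on $E$ if it falls on $\tau^mE$ and rises on $\tau^{-m}E$.
\end{Definition}

\begin{Remark}
\label{rmk:growth}
Lemma \ref{lem:restrict} has the following consequences.
\begin{enumerate}
\item Rising persists at all later translates of $E$, and falling at all
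earlier ones. If $X|_E\neq0$, then $X$ rises or falls on $E$.
\item There is a universal function $\gamma$, tending to infinity, such
that $\hom(\tau^{-n}p,X)\geq\gamma(n)$ for $p\in E$ whenever $X|_E$ has a
preinjective summand. The dual holds for preprojective summands.
\item If $P\in\cC$ has a path to a vertex of $E$, then $\nu P$ rises on
$E$. Indeed, $\nu P$ is non-zero on $\tau^sE$ for some $s\geq0$, and it
never falls since it vanishes at early times. Dually, $P$ falls on $E$ if
it receives a path from a vertex of $E$.
\end{enumerate}
\end{Remark}

Let $\delta$ be the null root of $E$. Fix a homogeneous simple regular
$E$-module $W_E$. Its proper submodules are preprojective of dimension
less than $\delta$. So there is a universal $n_0$ such that
$\tau_E^{-n_0}U$ maps onto $W_E$ for each non-zero preprojective $U$.
Dually, $W_E$ embeds in $\tau_E^{n_0}U$ for each non-zero preinjective
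$U$.

\begin{Lemma}
\label{lem:W}
Let $W$ be an $E$-module with dimension vector $\delta$ and
$\tau_EW\cong W$. Then $W$ is regular over $Q$, and there is an exact
sequence $0\to W\to\tau W\to I\to0$, where $I\neq0$ is injective with
socle supported on $E$ and its neighbours.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:restrict}, the module $W$ embeds in each $\tau^nW$ and
is a quotient of each $\tau^{-n}W$, so it is regular. A generic
$f:W\to\tau W$ is injective with $\tau^{-1}f$ surjective. By Serre
duality, the latter property says that $\Ext^1(-,f)$ is onto, so
$I=\Coker f$ is injective. For a simple module $S_j$,
\[
  \hom(S_j,I)=\chi(S_j,\tau W)-\chi(S_j,W)=-\chi(W,S_j)-\chi(S_j,W).
\]
This is the sum, over the arrows at $j$ outside $E$, of the value of
$\delta$ at the other end. It is positive for some $j$, since $Q$ is
connected and wild.
\end{proof}

\begin{Proposition}
\label{pro:visible}
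For each $m$ there is an $N$ with the following property. If $X$ is
$m$-active on $E$, then $\thick(\tau^jX\mid|j|\leq N)$ contains a vertex
of $\cC$ at distance at most $N$ from $E$.
\end{Proposition}

\begin{proof}
Suppose that $X|_{\tau^mE}$ or $X|_{\tau^{-m}E}$ has a regular
indecomposable summand, and let $W$ be the sum of the simple regular
modules in its tube. Otherwise the first has a preprojective summand and
the second a preinjective one, and we put $W=W_E$. In both cases, Lemma
\ref{lem:restrict} shows that $W$ is a quotient, and also a submodule, of
a sum of summands of objects $\tau^jX$ with $|j|\leq m+n_0+9$. Being the
image of a morphism between such sums, $W$ lies in the thick subcategory
they generate. Allowing one more translate gives $\tau W$, hence the
module $I$ of Lemma \ref{lem:W}. The summands of $I[-1]$ are vertices of
$\cC$ at distance at most three from $E$.
\end{proof}

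\begin{Proposition}
\label{pro:slice}
There is a universal $m$ with the following property. For each regular
module $X\neq0$ there is a slice $\Sigma$ such that every core vertex in
the support of $X$ on $\Sigma$ lies under a cell on which $X$ is
$m$-active.
\end{Proposition}

\begin{proof}
Suppose that $X|_E$ has a preinjective summand, and choose a slice
through $E$. Then $W=W_E$ embeds in $\tau^{n_0}X$. Let $\nu P$ be an
indecomposable summand of the module $I$ in Lemma \ref{lem:W}. For
preprojective $p$, that lemma gives
\[
  \hom(\tau^{-1}p,W)\geq\hom(p,W)+\hom(P,p).
\]
If $P\pth p$, then $\Hom(P,\tau^sp)\neq0$ for some $s\geq0$, and the
inequality implies $\Hom(\tau^{-1}p,W)\neq0$. Since $P$ is close to $E$,
there is a universal $m_0$ such that each successor $p$ of a vertex of
$E$ satisfies
\begin{equation}
\label{equ:positive}
  \Hom(\tau^{-s}p,X)\neq0\quad\text{for all }s\geq m_0.
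\end{equation}

Let $F$ consist of the successors of the vertices of all such cells,
together with the successors of one slice so late that $X$ is non-zero on
all of them. Then \eqref{equ:positive} holds on $F$. There are finitely
many $\tau$-orbits of cells, so Remark \ref{rmk:growth}(2) shows
$F\neq\cC$. Put $\Sigma=\{p\notin F\mid\tau^{-1}p\in F\}$.

Let $E\subseteq\Sigma$ be a cell with $X|_E\neq0$. This module has no
preinjective summand. If it has a regular summand, then $X$ rises and
falls on $E$. Otherwise, let $t\geq0$ be maximal such that
$X|_{\tau^{-t}E}$ has a preprojective summand; it exists by Remark
\ref{rmk:growth}(2). By \eqref{equ:positive}, $X$ is non-zero on
$\tau^{-t-m_0-1}E$, so it rises there. Hence $X$ is $(m_0+1)$-active on
$\tau^{-t}E$.
\end{proof}

\section{Unions of quiver categories}
\label{sec:union}

This section shows that a union of wild or Dynkin quiver categories has a
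heart with enough projectives; see Theorem \ref{thm:quiver}.

\begin{Setup}
Let $\sD$ be connected and not finite. Suppose that it is the union of a
directed family of finite subcategories
$\cD_\lambda\simeq\Db(kQ_\lambda)$, with $Q_\lambda$ connected and wild.
The number of vertices is unbounded, and we take it to be at least nine.
Fix an ultrafilter containing the final segments of the index set; {\em
almost all $\lambda$} refers to this ultrafilter.

Fix a non-rigid indecomposable object. For large $\lambda$, let
$\cC_\lambda$ be the transjective component of $\cD_\lambda$ for which
this object is a regular module. Let $\cC$ be the set of objects which
lie in $\cC_\lambda$ for all large $\lambda$. An AR triangle of $\sD$ is
an AR triangle of $\cD_\lambda$ for large $\lambda$. So $\cC$ is a union
of AR components, and a ball in $\cC$ is also a ball in $\cC_\lambda$ for
large $\lambda$.
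\end{Setup}

\begin{Lemma}
\label{lem:finite}
\begin{enumerate}
\item If $\cB$ is finite, then $\cB\cap\cC$ is a finite set, and equals
$\cB\cap\cC_\lambda$ for large $\lambda$.
\item Given $X\in\sD$ and $m$, there is a finite subset of $\cC$ which,
for large $\lambda$, contains all cells of $\cC_\lambda$ on which $X$ is
$m$-active.
\item Given $P,P'\in\cC$, there is a finite subset of $\cC$ which, for
large $\lambda$, contains each $q\in\cC_\lambda$ over the core with
$P\pth q\pth P'$ in $\cD_\lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For $\mu\leq\lambda$ we have
$\cC_\lambda\cap\cD_\mu\subseteq\cC_\mu$. Indeed, an object of
$\cC_\lambda$ lies on no cycle, and its position relative to the shifts
of the fixed non-rigid object determines its component. Choose $\mu$ with
$\cB\subsetneq\cD_\mu$. Then $\cB$ is orthogonal to a non-zero object of
$\cD_\mu$, so $\cB\cap\cC_\mu$ is finite. The sets $\cB\cap\cC_\lambda$
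decrease, so they stabilise.

(2) Apply (1) to a hull of the $\tau^jX$ with $|j|\leq N$, and use
Proposition \ref{pro:visible}.

(3) By Remark \ref{rmk:growth}(3), the object $\nu P\oplus P'$ is
$0$-active on any cell through $q$.
\end{proof}

From now on, a {\em vertex} is a family of vertices of the $Q_\lambda$,
up to agreement for almost all $\lambda$. It is {\em stable} if some
object of $\cC$ lies over it for almost all $\lambda$. A stable vertex
has finite valence and stable neighbours. Two core vertices are {\em
linked} if they are adjacent or attached to the same thread.

By Lemma \ref{lem:threads}, Proposition \ref{pro:slice} and Lemma
\ref{lem:finite}(2), there is a cell $E_0\subset\cC$. Fix $P_0\in E_0$,
lying over $v_0$, and an indecomposable $X_0$ with $X_0|_{E_0}=W_{E_0}$.
By Lemma \ref{lem:restrict}, the regular module $X_0$ has $v_0$ in its
support on every slice of $\cC_\lambda$.

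\begin{Lemma}
\label{lem:linked}
A core vertex $w$ which is linked to a stable core vertex $v$ is stable.
\end{Lemma}

\begin{proof}
This is clear if their distance is bounded. Otherwise they are joined by
a long thread, and the cells over $w$ avoid $v$. Choose $P\in\cC$ over
$v$, and an adjacent $P'\in\cC$ over the first vertex of the thread. For
a suitable $\mu$, the component of $Q_\mu\setminus\{v\}$ containing the
thread is not Dynkin. So there is an indecomposable $N\in\cD_\mu$ with
$\Hom^*(P,N)=0$ and $\hom(P',N)\geq2$.

Now work in $\cD_\lambda$. On any slice through $P$ and $P'$, the module
$N$ vanishes at $v$ and cannot be supported on the thread alone, so it is
non-zero at $w$. The objects over $w$ which lie on such a slice form an
interval $q_a,\ldots,q_b$ of their $\tau$-orbit. Let $E_t\ni q_t$ be the
translates of a cell. The last object $q_b$ receives a path from $P$ or
$P'$, and $q_a$ has a path to $P$ or $P'$. By Remark \ref{rmk:growth},
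the object $N\oplus P\oplus P'\oplus\nu P\oplus\nu P'$ falls on $E_a$,
rises on $E_b$, and is non-zero on all $E_t$ in between. So it is
$1$-active on some $E_t$, and Lemma \ref{lem:finite}(2) applies.
\end{proof}

Let $G$ be the set of core vertices reached from $v_0$ by finitely many
links. It is a countable, locally finite graph of stable vertices. Choose
a $\tau$-orbit in $\cC$ over each of them, with that of $P_0$ over $v_0$.
On these objects consider the light cone distance
\[
  r(P,P')=\inf\{\,n\mid\text{there is a path }P\pth\tau^{-n}P'\,\}.
\]
It satisfies the triangle inequality and $r(P,P)=0$. It may be $+\infty$,
but not $-\infty$, by Lemma \ref{lem:finite}(3). For finite sets we take
the minimum of $r$. A set is {\em flat} if $r\geq0$ on it.

\begin{Lemma}
\label{lem:T}
There is a flat set $T$ with one object over each vertex of $G$, such
that for $P\in T$ and $n\in\BZ$, only finitely many $R\in T$ have
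$r(P,R)\leq n$ or $r(R,P)\leq n$.
\end{Lemma}

\begin{proof}
Enumerate $G$ and put $T_0=\{P_0\}$. Suppose that a finite flat set $T_n$
is given. For $y\in G$, the number $s(y)=r(T_n,y)+r(y,T_n)$ is
non-negative and does not depend on the representative of the orbit. By
Lemma \ref{lem:finite}(3), only finitely many $y$ have $s(y)\leq1$. Let
$\Omega_n\subseteq G$ be a finite connected set containing these, the
vertices under $T_n$, and the $n$th vertex. Let $\partial_n$ be the set
of vertices outside $\Omega_n$ which are linked to it.

We extend $T_n$ to a flat set $T_{n+1}$ over $\Omega_n\cup\partial_n$
such that $r(T_n,y)\geq1$ and $r(y,T_n)\geq1$ for $y$ over $\partial_n$.
This is a finite system of difference constraints on powers of $\tau$, so
it can be solved if it has no negative cycle. By the triangle inequality,
a cycle avoiding $T_n$ has non-negative length. A cycle which passes
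through $T_n$ once, and through $y$, has length at least $s(y)$. It is
charged at most $2$, and only if it meets $\partial_n$, where $s\geq2$.

Put $T=\bigcup T_n$. For $R\in T\setminus T_{n+1}$, a path in
$\cC_\lambda$ from $T_n$ to a translate of $R$ passes over $\partial_n$.
Hence $r(T_n,R)\geq1+r(T_{n+1},R)$. So $r(T_n,R)\geq j$ for
$R\notin T_{n+j}$, and the same holds for $r(R,T_n)$.
\end{proof}

\begin{Lemma}
\label{lem:support}
Let $X$ be an indecomposable which is regular in $\cD_\lambda$ for large
$\lambda$, with $\Hom^*(X_0,X)\neq0$. Then $\Hom^*(R,X)=0$ for all but
finitely many $R\in T$.
\end{Lemma}

\begin{proof}
After a shift, $X$ is a regular module for almost all $\lambda$. Let
$\Sigma_\lambda$ be the slice of Proposition \ref{pro:slice} for
$X\oplus X_0$. The support of this module is connected and contains
$v_0$. By Lemma \ref{lem:finite}(2), it contains a bounded number of core
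vertices. So for some $n$, independent of $\lambda$, it is confined to
$\Omega_n$ and the attached threads. Put $\partial=\partial_{n+10}$. Each
$y\in\partial$ lies under a cell $E_y\subseteq\Sigma_\lambda$ on which
$X$ vanishes.

Let $R\in T\setminus T_{n+11}$ satisfy $\Hom(R,X)\neq0$, and suppose that
$R$ is later than $\Sigma_\lambda$; the other case is dual. By the mesh
relations, there is a path of arrows from $\Sigma_\lambda$ to $R$ along
which $X$ is non-zero and which is nowhere earlier than $\Sigma_\lambda$.
It passes through an object $q$ over some $y\in\partial$. Let $E$ be the
translate of $E_y$ through $q$. Since $X$ vanishes on the earlier cell
$E_y$, the module $X|_E$ is non-zero and preinjective.

Let $P_y\in T$ lie over $y$, and write $P_y=\tau^{-s}q$ in $\cC_\lambda$.
By Remark \ref{rmk:growth}(2), the integer $s$ is bounded above in terms
of $\hom(P_y,X)$, independently of $\lambda$ and $R$. So $r(P_y,R)$ is
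bounded above, and Lemma \ref{lem:T} leaves finitely many $R$.
\end{proof}

Let $\cH'$ be the heart given by the successors of $T$; see Remark
\ref{rmk:heart}. By Serre duality, a successor $p$ of $T$ is projective
in $\cH'$ if and only if $\tau p$ is not a successor of $T$. So the
objects of $T$ are projective, as is each successor of $T$ with a path to
a projective.

\begin{Lemma}
\label{lem:roof}
Let $\Pi\subseteq T$ be finite, and let $\Delta_\lambda$ be a family of
threads attached only to vertices under $\Pi$, one of these attachments
being fixed. Let $\Sigma_\lambda$ be the slice formed by the earliest
successors of $\Pi$ in $\cC_\lambda$. For almost all $\lambda$, the
objects of $\Sigma_\lambda$ over $\Delta_\lambda$ are projective in
$\cH'$.
\end{Lemma}

\begin{proof}
For almost all $\lambda$, the thread is of the same kind in Lemma
\ref{lem:threads}, and the objects of $\Sigma_\lambda$ over its attached
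ends are the same. Fix such a $\lambda$. Each vertex of $\Sigma_\lambda$
is reached from $\Pi$ by a path in $\Sigma_\lambda$. So it is enough to
treat an object $p$ over $\Delta_\lambda$ at which no arrow of
$\Sigma_\lambda$ starts. If there is one, then the attaching arrows point
from $\Pi$ into the thread.

Let $\bar p\in\Pi^\perp$ be the quotient of the projective module $p$ by
the trace of $\Pi$. It is a projective $\Delta_\lambda$-module, non-zero
at the attached ends. For almost all $\lambda'$, it is therefore an
indecomposable module supported on $\Delta_{\lambda'}$, and we claim that
it is projective there too.

If the thread has two attached ends, only one indecomposable is non-zero
at both, and it is projective. If it is a path with one attached end,
every indecomposable which is non-zero at that end is projective. In type
$D$, any two indecomposables which are non-zero at the attached end are
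related by a non-zero morphism, except for the projectives at the two
short leaves. The two possible objects $\bar p$ are such an unrelated
pair. This proves the claim.

So $\bar p\cong\bar p'$ for some $p'\in\Sigma_{\lambda'}$ over
$\Delta_{\lambda'}$. Both $p$ and $p'$ are extensions of $\bar p$ by
objects of $\add\Pi$, and have no $\Ext^1$ to $\Pi$. Hence the
isomorphism lifts in both directions, and $p\cong p'$ since these are
bricks.

A path $T\pth\tau p$ would lie in $\cC_{\lambda'}$ for almost all
$\lambda'$. It enters the thread through a translate of an object of
$\Pi$, which is not earlier than $\Pi$ since $T$ is flat. This gives
$\Pi\pth\tau p$, contradicting $p\in\Sigma_{\lambda'}$.
\end{proof}

\begin{Theorem}
\label{thm:quiver}
Let $\sD$ be connected, not finite, and a directed union of finite
subcategories given by connected quivers which are all wild or all
Dynkin. Then $\sD\simeq\Db(\cH')$ for a hereditary category $\cH'$ with
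enough projectives.
\end{Theorem}

\begin{proof}
The cokernels of morphisms between projectives of a hereditary category
are closed under kernels, cokernels and extensions. So it is enough to
show that the projectives of $\cH'$ generate $\sD$.

Take the wild case, and fix a large $\mu$. All but finitely many
indecomposable preinjective modules $X$ in $\cD_\mu$ have
$\Hom(X_0,X)\neq0$ and $\Hom(P_0,X)\neq0$, and are regular in
$\cD_\lambda$ for large $\lambda$ by Lemma \ref{lem:finite}(1). These
modules generate $\cD_\mu$. By Lemma \ref{lem:support}, such an $X$
vanishes on the objects of $T$ over $\partial_n$ for large $n$.

Apply Lemma \ref{lem:roof} with $\Pi=T_{n+1}$. On $\Sigma_\lambda$, the
indecomposable module $X$ is supported on $\Omega_n$ and the attached
threads. The projective resolutions of its composition factors only
involve objects of $\Sigma_\lambda$ over these vertices and over
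$\partial_n$. These are all projective in $\cH'$.

In the Dynkin case, $Q_\lambda$ has type $A$ or $D$ for large $\lambda$.
Choose an indecomposable $P$ whose AR triangle has two middle terms, and
put $T=\Pi=\{P\}$. Removing the vertex under $P$ leaves two components of
the kinds in Lemma \ref{lem:threads}. The proof of Lemma \ref{lem:roof}
applies to them. So for almost all $\lambda$, the whole slice
$\Sigma_\lambda$ is projective in $\cH'$, and it generates $\cD_\lambda$.
\end{proof}

\section{The classification}
\label{sec:A}

This section deals with unions of curves, and then proves Theorems A
and C.

\begin{Definition}
\label{def:curve}
A {\em threaded curve} consists of a smooth projective curve $C$,
distinct points $x_1,\ldots,x_s$, and linearly ordered sets
$I_1,\ldots,I_s$. Each $I_j$ has a least and a greatest element, all
elements but the least have an immediate predecessor, and all but the
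greatest have an immediate successor. Put $I=\prod I_j$. The sheaves
\[
  \cO_{ab}=\cO_C\Big(-\sum_{j:\,a_j>b_j}x_j\Big),\qquad a,b\in I,
\]
are the morphism sheaves of an $\cO_C$-linear category. The {\em coherent
sheaves} on the threaded curve are its locally finitely presented
modules. They form a category $\coh(C,I)$.
\end{Definition}

\begin{Remark}
\label{rmk:curve}
If $I$ is finite, this is the category of coherent sheaves on the
weighted curve with weights $|I_j|$. In general, $\coh(C,I)$ is the
directed union of the categories $\coh(C,I')$ for finite
$I'=\prod I'_j\subseteq I$, along the exact fully faithful induction
functors. So it is $\Ext$-finite and hereditary.

Let $\cO(a)$ be the line bundle represented by $a\in I'$. Its AR
translate in $\coh(C,I')$ is a twist of $\cO(a')$ by a line bundle on
$C$, where $a'_j$ is the cyclic predecessor of $a_j$ in $I'_j$. Inverse
translation uses successors. Hence the conditions in Definition
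\ref{def:curve}, including the finiteness of $s$, say precisely that
$\tau^{\pm1}$ stabilises on line bundles as $I'$ grows. Line bundles
generate the derived category, so $\tau^{\pm1}$ then stabilises on each
object, and $\coh(C,I)$ has Serre duality.
\end{Remark}

\begin{Proposition}
\label{pro:curve}
Let $\sD$ be a directed union of finite subcategories
$\Db(\coh\mathbb X_\lambda)$, where the $\mathbb X_\lambda$ are weighted
curves whose canonical bundles all have negative degree or all have
positive degree. Then $\sD\simeq\Db(\coh(C,I))$ for a threaded curve.
\end{Proposition}

\begin{proof}
Let $\cB=\Db(\coh\mathbb X)\subseteq\cB'=\Db(\coh\mathbb X')$ be two
members of the family. Let $S$ be the simple sheaf at an unweighted point
$x$ of $\mathbb X$. We claim that $S$ has rank zero in $\cB'$.

In negative degree this follows from $\chi(S,S)=0$, since the quadratic
form of $\cB'$ is semidefinite and its radical has rank zero. In positive
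degree, let $L$ be a line bundle on $\mathbb X$. There are paths
$L\pth\tau^{-j}L\pth L(-x)$ for $j\gg0$, so any two of the $L(nx)$ are
joined by paths in both directions. They therefore lie in a single shift
of $\coh\mathbb X'$. Their ranks $\rk L+n\rk S$ do not change sign, which
forces $\rk S=0$.

Being a torsion brick with a self-extension, $S$ has the numerical class
of a point of $\mathbb X'$, up to sign. So the indecomposables of
$\cB^\perp\cap\cB'$ have rank zero. This subcategory is admissible, so it
is generated by an exceptional sequence of torsion sheaves. By
\cite{GL}, the perpendicular category of an exceptional torsion sheaf of
length $\ell$ is the product of a weighted curve and a quiver of type
$A_{\ell-1}$. The former is the perpendicular category of the composition
factors. Since $\cB$ is connected, it is the perpendicular category of a
set of simple exceptional sheaves. So up to a shift, the inclusion is the
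standard embedding which reduces weights. It is exact, preserves line
bundles, and is linear over the common underlying curve $C$.

Normalise the shifts by a fixed line bundle $\cO$, and let $\cH'$ be the
union of the $\coh\mathbb X_\lambda$. For $x\in C$, let $I_x$ be the
chain of line bundles $L\in\cH'$ with $\cO\subseteq L\subsetneq\cO(x)$.
Sums of such line bundles give objects $\cO(a)$ whose morphism sheaves
are the $\cO_{ab}$. Taking morphism sheaves from the $\cO(a)$ identifies
each $\coh\mathbb X_\lambda$ with some $\coh(C,I')$, compatibly with the
embeddings. Since $\sD$ has a Serre functor, $\tau^{\pm1}$ stabilises on
line bundles. By Remark \ref{rmk:curve}, the chains $I_x$ define a
threaded curve.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $\sD$ is finite, use Remark \ref{rmk:known}(1). Otherwise, Theorem
\ref{thm:hull} shows that $\sD$ is the directed union of its finite
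subcategories. The connected ones are cofinal, since $\sD$ is connected.
By Remark \ref{rmk:known}(1), a cofinal family is of one of the following
kinds: Dynkin quivers; wild quivers; tubes; or weighted curves with
canonical degree of a fixed sign. Euclidean quivers count as weighted
curves of negative degree.

For Dynkin or wild quivers, use Theorem \ref{thm:quiver} and Remark
\ref{rmk:known}(2).

Any two indecomposables of a tube are joined by paths in both directions,
so its derived category has only one hereditary heart up to shift. In the
case of tubes, $\cH$ is therefore a directed union of exactly embedded
tubes. Two subobjects of an indecomposable lie in one of them, so they
are comparable. As $\cH$ is not directed, Remark \ref{rmk:known}(3)
applies.

For curves of non-zero degree, use Proposition \ref{pro:curve}. Degree
zero cannot occur. Indeed, a non-zero admissible subcategory of a
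weighted curve is saturated, so has no tube as a component, and has
positive numerical rank. Hence the rank grows along proper inclusions,
whereas tubular and elliptic curves have rank at most $10$.

The converse follows from \cite{BvR14}, \cite{vR12} and Remark
\ref{rmk:curve}.
\end{proof}

\begin{proof}[Proof of Theorem C]
The hypothesis implies that $\sD$ has a single AR component $\Gamma$ up
to shift, that $\Gamma$ has infinitely many $\tau$-orbits, and that no
object is $\tau$-periodic. This excludes finite $\sD$, tubes, and
threaded curves. It excludes big tubes, in which the component of a
simple object omits the objects of infinite length. It also excludes
unions of wild quivers, where $\cC$ is a non-empty union of components of
rigid objects.

So $\sD$ is a union of categories of Dynkin type $A$ or $D$, of unbounded
rank. Choose an irreducible morphism in $\Gamma$ between objects with two
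middle terms in their AR triangles. In each large $\cD_\lambda$, its cone
lies over a leaf, and in type $D$ this is the end of the long arm. Hence
the component of the cone is $\BZ A_\infty$, and so is $\Gamma$.

A zigzag section of $\Gamma$ is flat, and it generates $\sD$ through AR
triangles. It consists of projectives in the heart given by its
successors. So this heart is the category of finite dimensional
representations of the zigzag quiver of type $A_\infty$. Thus the
hypothesis determines $\cH$ up to derived equivalence. The category of
\cite{HJ} is the cluster category of a hereditary category by
\cite[sec.\ 2.1]{KR}, as noted in \cite{HJ}, and its AR quiver is
$\BZ A_\infty$. The theorem follows.
\end{proof}

\section{Questions}
\label{sec:Q}

We close with three problems which the results above leave open.

(1) What is the classification over an arbitrary field? Algebraic
closedness was essential in Hopf's lemma and in Tsen's theorem.

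(2) Theorem C concerns orbit categories of hereditary categories. Can a
general $2$-Calabi-Yau triangulated category have AR quiver
$\BZ A^\infty_\infty$ or $\BZ D_\infty$?

(3) Which maximal rigid subcategories of the cluster category of a
threaded curve are functorially finite? Is there a criterion in terms of
fountains, as in \cite[thm.\ B]{HJ}?

\end{document}
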